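# NON-EXISTENCE OF PROBABILISTICALLY STRONG SOLUTIONS FOR THE STOCHASTIC LANDAU–LIFSHITZ–GILBERT EQUATION IN THREE DIMENSIONS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the three-dimensional stochastic Landau–Lifshitz–Gilbert (LLG) equation need not have a probabilistically strong solution satisfying the energy inequality. For large damping we construct a deterministic initial datum of arbitrarily small energy, smooth except at one point, and a noise coefficient of any prescribed finite smoothness. For these data, martingale solutions satisfying the energy inequality exist, but none is a function of the driving Wiener process, on any time interval. The proof uses self-similar solutions to reproduce Tsirelson's recursion across a sequence of scales. It follows that no subsequence of the $\theta$-linear finite element scheme converges in probability.

**Contents.** 1. Introduction. 2. Definition of a dissipative solution and the main result. 3. The relative energy. 4. Gluing of classical solutions. 5. The auxiliary self-similar solutions. 6. Stability of dissipative solutions. 7. The gate. 8. The main result. 9. Appendix.

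## 1. Introduction

The state of a ferromagnet occupying a domain $D\subset\mathbb R^3$ is a field $M$ with values in the unit sphere $\mathbb S^2$. If only the exchange energy is retained, $M$ obeys the Landau–Lifshitz–Gilbert (LLG) equation
$$\partial_tM=\lambda_1M\times\Delta M-\lambda_2M\times(M\times\Delta M),\qquad\lambda_2>0. \tag{1.1}$$
For $\lambda_1=0$ this is the harmonic map heat flow. Following Brown [7], thermal fluctuations are modelled by a random field. We consider
$$\begin{cases}dM=\big(\lambda_1M\times\Delta M-\lambda_2M\times(M\times\Delta M)\big)dt+(M\times g)\circ dW,\\ \partial M/\partial n=0\ \text{ on }\partial D,\qquad M(0)=M_0,\end{cases}\tag{1.2}$$
where $W$ is a real Wiener process and $g$ is a given vector field.

Weak martingale solutions of (1.2) were constructed by Brzeźniak, Goldys and Jegaraj [8], and were obtained as limits of numerical schemes in [3, 5, 17, 19]. All these constructions change the probability space. This is so even in the work of Goldys, Grotowski and Le [17], our starting point, where the Doss–Sussmann technique turns (1.2) into a PDE that is discretised path by path. One would like to know whether the change of space can be avoided. In other words, does (1.2) have a *strong* solution, one adapted to the filtration of $W$? Only then is the magnetisation a response to the noise. The question is discussed explicitly by Chugreeva and Melcher [10].

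Strong solutions exist in dimension one [9] and, as solutions of Struwe type, in dimension two [18, 20]. They also exist locally in time for regular data [21], and for a higher-order exchange energy [10]. In dimension three, weak solutions of (1.1) are not unique [4, 11]. This blocks the Yamada–Watanabe argument, but it does not prevent some solution from being strong. The closest result is due to Lasarzik, Metzger and Reiter [23]. For $\lambda_1=0$ and $H^2$ data they obtain strong solutions in a relaxed, energy-variational sense, in which the constraint $|M|=1$ is weakened to $|M|\le1$.

The aim of this paper is to show that, for data of finite energy, the answer is negative. The constraint, the energy inequality and adaptedness to $W$ cannot in general hold together (Theorem 2.3). In particular, the change of probability space in [17, 19] is unavoidable (Corollary 2.4).

The obstruction is the one found by Tsirelson [27], in the discrete form studied by Yor [28]. Suppose that $t_n\downarrow0$, that $s_n=\pm1$ is observed at time $t_n$, and that
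$$s_n=\eta_ns_{n+1},\tag{1.3}$$
where $\eta_n$ is a fair sign determined by the increments of $W$ on $[t_{n+1},t_n]$. Then $s_n$ is independent of $W$. We choose $M_0$ and $g$ so that every solution obeys a relation of this kind, up to events of summable probability. Three mechanisms are used.

- A homogeneous datum with two stable self-similar solutions stores the sign $s_n$.
- A strongly unstable self-similar solution amplifies the noise, which is very weak at small scales.
- A symmetric arrangement of these two, which we call the gate, multiplies the stored sign by the sign of the amplified noise.

The main difficulty is to control all weak solutions, about whose regularity nothing is known. This is done in Proposition 6.1.

Several ideas come from earlier work. Non-uniqueness of self-similar solutions of the harmonic map flow was studied in [15, 16]. Bifurcation and instability in similarity variables, and the gluing of the resulting solutions, were used for the Navier–Stokes equations in [1, 22]. The relative energy method for LLG is due to [12, 13], and a stochastic version is in [23]. Circuits acting across scales appear in model equations in [24, 26].

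In Section 2 we define solutions and state the results. Sections 3 and 4 provide tools for weak and classical solutions. Section 5 constructs the self-similar solutions, and Section 6 shows that they attract weak solutions. The gate is built in Section 7 and the results are proved in Section 8. The Appendix collects standard facts and the existence of martingale solutions.

The letter $c$ stands for positive constants, including exponents, whose value may change from line to line.

## 2. Definition of a dissipative solution and the main result

Throughout, $D\subset\mathbb R^3$ is a bounded Lipschitz domain containing $0$, and $g\in C^2_c(D;\mathbb R^3)$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the $L^2$ product and norm. After a linear change of time, which multiplies $g$ by a constant, we may assume $\lambda_1^2+\lambda_2^2=\lambda_2$. Put $\lambda=\lambda_1/\lambda_2$.

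Let $Z_t(x)$ be the exponential of the skew map $u\mapsto W_t\,u\times g(x)$, and let
$$\mathcal A_tu=Z_t^{-1}\Delta(Z_tu)-\Delta u .$$
This is a symmetric first-order operator, whose coefficients are controlled by $|W_t|\,\|g\|_{C^2}$. By [17, Section 4], the substitution $M=Zm$ turns (1.2) into
$$\partial_tm-\lambda\,m\times\partial_tm=P_m(\Delta m+\mathcal Am),\tag{2.1}$$
where $P_m$ is the projection onto $m^\perp$.

**Definition 2.1.** Given a continuous path $W$, a *dissipative solution* on $[0,T]$ is a map $m\in L^\infty(0,T;H^1(D))\cap H^1(0,T;L^2(D))$ with $|m|=1$ and $m(0)=M_0$, such that for a.e. $t$ and all $\phi\in C^1(\overline D;\mathbb R^3)$
$$\langle\partial_tm-\mathcal Am,m\times\phi\rangle-\lambda\langle\partial_tm,\phi\rangle+\langle\nabla m,m\times\nabla\phi\rangle=0,\tag{2.2}$$
and for all $t$
$$\mathfrak d(t):=\tfrac12\|\nabla M_0\|^2-\tfrac12\|\nabla m(t)\|^2-\int_0^t\|\partial_tm\|^2+\int_0^t\langle\mathcal Am,\partial_tm\rangle\ \ge0.\tag{2.3}$$

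A *dissipative martingale solution* of (1.2) consists of a filtered probability space, an $(\mathcal F_t)$-Wiener process $(W_t)_{t\ge0}$ and an adapted process $M$, such that $Z^{-1}M$ is almost surely a dissipative solution. It is *strong* if $M$ is adapted to the completed filtration of $W$.

**Remark 2.2.** We have $\|\nabla M\|^2=\|\nabla m\|^2-\langle\mathcal Am,m\rangle$. By Itô's formula for the last term, (2.3) is the usual energy inequality
$$\tfrac12\|\nabla M(t)\|^2+\lambda_2\int_0^t\|M\times\Delta M\|^2\le\tfrac12\|\nabla M_0\|^2+\int_0^t\langle\nabla M,M\times\nabla g\rangle\circ dW .$$
It is required only from time $0$, and no local version is assumed. Dissipative martingale solutions exist for every $M_0\in H^1(D;\mathbb S^2)$; see Lemma 9.4.

**Theorem 2.3.** *For every integer $k\ge2$ there is $\lambda_0>0$ with the following property. Let $|\lambda_1|\le\lambda_0\lambda_2$, let $M_*:D\to\mathbb S^2$ be smooth and constant near $\partial D$, and let $\epsilon>0$. Then there exist*

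- *$M_0\in H^1(D;\mathbb S^2)$ and $g\in C^k_c(D;\mathbb R^3)$, smooth in $D\setminus\{0\}$, with $\|M_0-M_*\|_{H^1}+\|g\|_{C^k}\le\epsilon$,*
- *times $t_n\downarrow0$ and functions $\phi_n\in C_c^\infty(D;\mathbb R^3)$,*

*such that every dissipative martingale solution of (1.2), on any interval $[0,T]$, satisfies*
$$\mathbb P\big(\langle M(t_n),\phi_n\rangle>0\ \big|\ W\big)\longrightarrow\tfrac12\qquad\text{almost surely}.\tag{2.4}$$
*In particular, no such solution is measurable with respect to $W$, and there is no strong one. If $\lambda_1=0$, then $g$ can be taken in $C_c^\infty$.*

**Corollary 2.4.** *Let $M_0$ and $g$ be as in Theorem 2.3. Consider the scheme of [17, Algorithm 5.1] with $\theta\in(1/2,1]$, on shape-regular meshes satisfying the angle condition imposed there. Let the discrete initial data be deterministic and converge to $M_0$ in $H^1$. Then no sequence of approximations with mesh size and time step tending to zero converges in probability in $L^2((0,T)\times D)$.*

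The theorem does not cover small damping, solutions violating (2.3), or smooth data beyond their first singular time.

## 3. The relative energy

In this section we compare a dissipative solution with a regular map $v$ into $\mathbb S^2$. The *residual* of $v$ is
$$f=\partial_tv-\lambda v\times\partial_tv-P_v(\Delta v+\mathcal Av).$$

**Lemma 3.1.** *Let $m$ be a dissipative solution. Let $v$ equal a fixed vector near $\partial D$, with $v,\nabla v,\nabla^2v,\partial_tv,\nabla\partial_tv$ continuous. Put*
$$w=m-v,\qquad\zeta=\partial_tv\times v,\qquad\alpha=|\nabla v|^2-v\cdot\mathcal Av.$$
*Then $\frac12\|\nabla w\|^2+\mathfrak d$ is absolutely continuous, and*
$$\frac d{dt}\Big(\tfrac12\|\nabla w\|^2+\mathfrak d\Big)=\langle-\partial_tw+\alpha w+\mathcal Aw-f,\ \partial_tw-w\times\zeta\rangle+\langle\nabla w,w\times\nabla\zeta\rangle.\tag{3.1}$$

*Proof.* Expanding the square and using (2.3), the left side equals
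$$-\langle\partial_tm-\mathcal Am-\Delta v,\partial_tm\rangle-\langle\nabla w,\nabla\partial_tv\rangle .$$
Since $v\times\zeta=\partial_tv$, integration by parts gives
$$\langle\nabla m,m\times\nabla\zeta\rangle=-\langle\Delta v,m\times\zeta\rangle+\langle\nabla w,\nabla\partial_tv\rangle+\langle\nabla w,w\times\nabla\zeta\rangle.$$
Insert this in (2.2) with $\phi=\zeta$, and put $z=\partial_tm-m\times\zeta=\partial_tw-w\times\zeta$. The left side of (3.1) becomes
$$-\langle\partial_tm-\mathcal Am-\Delta v,z\rangle-\lambda\langle\partial_tm,\zeta\rangle+\langle\nabla w,w\times\nabla\zeta\rangle.$$
By the definition of $f$,
$$\partial_tm-\mathcal Am-\Delta v=\partial_tw-\mathcal Aw-\lambda\zeta+\alpha v+f.$$
It remains to use $\zeta\cdot z=\zeta\cdot\partial_tm$ and $v\cdot z=-w\cdot z$. The last identity holds because $m\cdot z=0$. ∎

**Lemma 3.2.** *Suppose in addition that $\|g\|_{C^2}\le1$, $|W|\le1$ and, for some $t_0\ge0$,*
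$$|\nabla v|^2+|\partial_tv|+|\nabla\partial_tv|^{2/3}\le C_0/(t+t_0).\tag{3.2}$$
*Let $e(t)=(t+t_0)^{-1}\|w\|^2+\|\nabla w\|^2+2\mathfrak d$. Then for $s\le t\le1-t_0$, with $c=c(C_0)$,*
$$e(t)+\int_s^t\|\partial_tw\|^2\le\Big(\frac{t+t_0}{s+t_0}\Big)^ce(s)+c\int_s^t\Big(\frac{t+t_0}{t'+t_0}\Big)^c\|f(t')\|^2dt'.$$

*Proof.* By (3.1) and Young's inequality, $e'+\|\partial_tw\|^2\le c\,e/(t+t_0)+c\|f\|^2$. ∎

We measure distances by the scale-invariant quantities
$$\|w\|_t^2=t^{-3/2}\|w\|^2+t^{-1/2}\|\nabla w\|^2,\qquad\mathcal N_t(m,v)^2=\|m(t)-v(t)\|_t^2+2t^{-1/2}\mathfrak d(t).$$

## 4. Gluing of classical solutions

Classical solutions are considered on $\mathbb R^3$, with $|\lambda|\le1$, and with $g=0$ unless stated otherwise. We use the following notation.

- $u_r(t,x)=u(t/r^2,x/r)$ is the parabolic rescaling.
- $\chi$ is a smooth, radial, nonincreasing function, equal to $1$ on $B_1$ and supported in $B_2$. We put $\chi_r=\chi(\cdot/r)$.
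- $w=O(t^\infty)$ means that $\|w(t)\|_{H^5}\le c_Nt^N$ for every $N$.
- A map $v$ is *tame* if $|\nabla^jv|+t|\nabla^j\partial_tv|\le c_jt^{-j/2}$ for all $j$, and $\|\nabla^j\partial_tv\|\le ct^{-1/4-j/2}$ for $j\le4$. These bounds are invariant under rescaling.

Let $\epsilon_1$ be a small absolute constant. A solution $u$ *takes the datum $u_0$ regularly* in a bounded open set $O$ if, for small $t$,
$$\sqrt t\,|\nabla u|\le\epsilon_1\ \text{ in }O,\qquad\|u(t)-u_0\|_{L^2(O)}\le c\sqrt t.\tag{4.1}$$

**Lemma 4.1.** *Let $u,u'$ be classical solutions of (2.1) in $O$, with $g$ smooth and $|W|\le1$. Suppose that they take the same datum regularly in $O$. Then $u-u'$, $\partial_t(u-u')$ and all their space derivatives are $O(t^\infty)$ on compact subsets of $O$. The constants depend only on the sets, on $g$ and on the constant in (4.1).*

*Proof.* Write (2.1) as
$$(1+\lambda^2)\partial_tu=\Delta u+|\nabla u|^2u+\lambda\,\mathrm{div}(u\times\nabla u)+(P_u+\lambda u\times)\mathcal Au.\tag{4.2}$$
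Test the equation for $w=u-u'$ with $\phi^2w$, where $\phi$ is a cut-off. This gives
$$\frac d{dt}\|\phi w\|^2\le\frac{c\epsilon_1^2}t\|\phi w\|^2+c_\phi\|w\|^2_{L^2(\operatorname{supp}\phi)}.$$
Choose $\epsilon_1$ with $c\epsilon_1^2\le1/2$. A bound $O(t^j)$, $j\ge1$, for the last term then gives $\|\phi w\|^2=O(t^{j+1})$. Iterate on nested sets, and interpolate with the interior estimates of Lemma 9.1. ∎

In this situation, let $\phi$ be a cut-off whose transition region is compactly contained in $O$. To *glue* $u$ and $u'$ is to normalise $\phi u+(1-\phi)u'$ to unit length. By Lemma 4.1 the glued map is defined for small $t$ and has residual $O(t^\infty)$.

**Lemma 4.2.** *(a) Let $v$ be tame, with residual $O(t^\infty)$. There is $\tau>0$ such that the solutions $u^{(s)}$ with $u^{(s)}(s)=v(s)$, $s\in4^{\mathbb Z}$, exist on $[s,\tau]$. As $s\to0$ they converge to a tame solution $u$, with*
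$$u-v=O(t^\infty),\qquad\sup_t\|u^{(s)}(t)-u(t)\|_{H^5}=O(s^\infty).$$

*(b) Let $u$ be a tame solution on $(0,T']$. There is $N_0$ such that, for small $s$, the map sending $\lambda$ and the value at time $s$ to the value at time $T'$ is defined on the ball of radius $s^{N_0}$ about $(\lambda,u(s))$ in $\mathbb R\times H^5$. Its first three derivatives are bounded there by $s^{-N_0}$.*

*(c) All constants depend only on the assumed bounds. Suppose that $v$ depends on parameters, with uniform bounds. If each $v(s)$ is continuous in the parameters in $H^5$, then so is $u(t)$. If $v(s)$ is Lipschitz with constant $s^{-c}$, then $u(t)$ is Hölder continuous with any exponent less than one.*

*Proof.* Rescale each interval $[4^js,4^{j+1}s]$ to $[1,4]$ and apply Lemma 9.1. Each step multiplies errors by a fixed constant, so an error made at time $s$ grows by at most $(t/s)^c$ up to time $t$. Hence $u^{(s)}-v=O(t^\infty)$ uniformly in $s$, which gives existence up to a fixed $\tau$. Likewise $u^{(s/4)}-u^{(s)}=O(s^\infty)$. This proves (a).

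Part (b) is the chain rule for $O(|\log s|)$ maps with uniformly bounded derivatives. Part (c) follows from (a) and (b). For the last assertion, take $s$ to be a small power of the parameter increment. ∎

**Remark 4.3.** Suppose that $\|u(t)-u(0)\|\le ct^{3/4}$, and that $\sqrt t|\nabla u|\le\epsilon_1$ for large $|x|$, on the whole interval of existence. Then the rescalings $u_r$ take their data regularly in any annulus about the origin, uniformly as $r\to0$.

This applies to the compact families constructed below, on bounded time intervals. For small $t$ both conditions hold by construction. For the remaining times they follow from compactness in $H^5$.

## 5. The auxiliary self-similar solutions

Let
$$E(\theta,\varphi)=(\cos\varphi\cos\theta,\cos\varphi\sin\theta,\sin\varphi).$$
For $\lambda=0$, the map $E(\theta,\varphi)$ is a solution if
$$\partial_t\theta=\Delta\theta-2\tan\varphi\,\nabla\varphi\cdot\nabla\theta,\qquad\partial_t\varphi=\Delta\varphi+\sin\varphi\cos\varphi\,|\nabla\theta|^2.\tag{5.1}$$
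For every $\lambda$, the equation is invariant under
$$(Su)(x)=\mathrm{diag}(1,-1,-1)\,u(-x_1,x_2,x_3),$$
provided that $g$ is replaced by $Sg$. For $\Lambda\ge0$ put
$$\omega(x)=x_1/|x|,\qquad\Omega_\Lambda=E(\Lambda\omega,0),\qquad\Theta_\Lambda=e^{\Delta}(\Lambda\omega),\qquad\mathcal V_\Lambda=|\nabla\Theta_\Lambda|^2.$$

Let $X=H^5(\mathbb R^3)^2$. We say that $u$ has the *state* $h=(\vartheta,\varphi)\in X$ at time $t$ if
$$u(t,\sqrt t\,\cdot)=E(\Theta_\Lambda+\vartheta,\varphi).$$
Let $\mathcal R$ send the state of a solution at time $t$ to its state at time $4t$. By Lemma 9.1, $\mathcal R$ is analytic in $(h,\Lambda,\lambda)$ for small $h$ and $\lambda$. It commutes with the action $Sh=-h(-y_1,y_2,y_3)$.

For $\lambda=0$ we have $\mathcal R(0)=0$, and (5.1) gives
$$D\mathcal R(0)=(4^{\mathcal L_0},4^{\mathcal L_\Lambda}),\qquad\mathcal L_\Lambda=\Delta+\tfrac12y\cdot\nabla+\mathcal V_\Lambda.$$

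Let $\varpi=e^{|y|^2/4}$. On $L^2(\varpi\,dy)$ the operator $\mathcal L_0$ is self-adjoint, with compact resolvent and top eigenvalue $-3/2$; see [14]. So $\mathcal L_\Lambda$ also has discrete spectrum there, and its eigenvalues are continuous and strictly increasing in $\Lambda$. The top eigenvalue $\gamma(\Lambda)$ is simple and tends to infinity with $\Lambda$. Let $\psi>0$ be its normalised eigenfunction, and put $\psi^*=\varpi\psi$. Define $\Lambda_*$ by $\gamma(\Lambda_*)=0$.

**Lemma 5.1.** *Outside the disc of radius $4^{-3/4}$, the operator $4^{\mathcal L_\Lambda}$ has the same spectrum on $H^5$ as on $L^2(\varpi\,dy)$, with the same multiplicities. If $\gamma(\Lambda)\ge0$, then $\psi^*\in L^2\cap L^\infty$.*

*Proof.* On $L^2$ we have $\|4^{\mathcal L_0}\|\le4^{-3/4}$. The difference $4^{\mathcal L_\Lambda}-4^{\mathcal L_0}$ is compact, because $\mathcal V_\Lambda$ vanishes at infinity. The spectral projections outside the disc therefore have finite rank. The weighted eigenfunctions span a dense subspace of $L^2$, so they span the ranges of these projections.

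The top projection is $\langle\cdot,\psi^*\rangle\psi$, whence $\psi^*\in L^2$. Finally, $4^{\mathcal L_\Lambda}$ and its adjoint map $L^2$ into $H^5$. ∎

### 5.1. Two stable solutions

**Lemma 5.2.** *Let $\Lambda>\Lambda_*$ be close to $\Lambda_*$, and let $|\lambda|$ be small depending on $\Lambda$. There are an interval $I=[-a_*,a_*]$, a $C^4$ curve $\mathsf h:I\to X$ and an odd increasing diffeomorphism $F$ of $I$, such that*
$$\mathcal R\mathsf h(a)=\mathsf h(F(a)),\qquad\mathsf h(-a)=S\mathsf h(a).$$
*They are continuous in $\lambda$, and $\mathsf h(I)$ shrinks to $0$ as $(\Lambda,\lambda)\to(\Lambda_*,0)$. The following hold uniformly for small $\lambda$.*

*(a) Let $K$ be $I$, $\{a_*\}$ or $\{-a_*\}$. For some $\kappa<1$ and all $h$ near $\mathsf h(K)$,*
$$\mathrm{dist}(\mathcal R^jh,\mathsf h(K))\le c\kappa^j\,\mathrm{dist}(h,\mathsf h(K)).$$

*(b) The local stable manifold of $\mathsf h(0)$ is the zero set of a function $\sigma$, smooth in $(h,\lambda)$, with $\sigma\circ S=-\sigma$ and $d\sigma(0,\psi)>0$. If $\pm\sigma(h)>0$, then $\mathcal R^jh\to\mathsf h(\pm a_*)$.*

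*(c) For $\lambda=0$ we have $\mathsf h(0)=0$ and $\sigma(\vartheta,0)=0$, and the second component of $\mathsf h(a_*)$ is positive.*

*Proof.* At $(\Lambda_*,0)$ the operator $D\mathcal R(0)$ has the simple eigenvalue $1$, and the rest of its spectrum lies in a smaller disc. The eigenvector $(0,\psi)$ is reversed by $S$. The equivariant centre manifold theorem [25] gives a locally invariant $C^4$ curve $\mathsf h(a)$, depending on the parameters, with $\mathsf h(-a)=S\mathsf h(a)$. On it $\mathcal R$ acts by an odd map $F$.

We compute the cubic term of $F$ at $(\Lambda_*,0)$. Insert $\vartheta=a^2\vartheta_2$ and $\varphi=a\psi+O(a^3)$ in (5.1), written in similarity variables. This gives $\mathcal L_0\vartheta_2=\nabla(\psi^2)\cdot\nabla\Theta$ and
$$F(a)=a-c_3(\log4)a^3+o(a^3),\qquad c_3=\int\big(\tfrac23\mathcal V\psi^4-2\psi^2\nabla\Theta\cdot\nabla\vartheta_2\big)\varpi .$$
Since $\mathrm{div}(\varpi\nabla\Theta)=0$ and $\mathcal L_{\Lambda_*}\psi=0$, we have
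$$\int\psi^2\nabla\Theta\cdot\nabla\vartheta_2\,\varpi=\int|\nabla\vartheta_2|^2\varpi,\qquad\int\mathcal V\psi^4\varpi=3\int\psi^2|\nabla\psi|^2\varpi .$$
For $z=(-\frac12\psi^2+i\vartheta_2)e^{i\Theta}$ these identities yield
$$c_3=2\int\big(|\nabla z|^2-\mathcal V|z|^2\big)\varpi .$$
This is nonnegative, because $\gamma(\Lambda_*)=0$. It vanishes only if $z=z_0\psi$ with $z_0\in\mathbb C$. In that case $-\psi/2=\mathrm{Re}(z_0e^{-i\Theta})$, and letting $|y|\to\infty$ along all rays gives $z_0=0$, which is impossible. Thus $c_3>0$.

It follows that $F'''<0$ near $0$ for all nearby parameters. At $\lambda=0$ we have $F'(0)=4^{\gamma(\Lambda)}>1$. So for the stated parameters $F$ has exactly three small fixed points: $0$, which is hyperbolic and repelling, and $\pm a_*$, which are hyperbolic and attracting.

For (a), write $h=\mathsf h(a)+e$, with $e$ in the stable subspace. In an equivalent norm, one step of $\mathcal R$ contracts $e$ and sends $a$ to $F(a)+O(\|e\|)$. Moreover, $F$ contracts the distance to $K$ near $K$. This proves (a).

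For (b), let $\sigma$ be the unstable coordinate minus the graph function of the stable manifold. An orbit with $\pm\sigma>0$ leaves a neighbourhood of $\mathsf h(0)$ close to the corresponding branch of $\mathsf h(I)$. That branch lies in the open basin of $\mathsf h(\pm a_*)$.

For (c), the orbit of $(\vartheta,0)$ is given by the heat equation and tends to $0$. The orbit of a small positive multiple of $(0,\psi)$ tends to $\mathsf h(a_*)$, and it keeps $\varphi\ge0$ by (5.1). In the limit $\varphi\not\equiv0$, so $\varphi>0$ by the strong maximum principle. ∎

For $a\in I$, let $U^a$ be the solution whose state at time $4^j$ is $\mathsf h(F^j(a))$ for all $j\in\mathbb Z$. It is tame, and it takes the datum $\Omega_\Lambda$ regularly away from the origin. Also $U^a(4t,2x)=U^{F(a)}(t,x)$.

### 5.2. Truncation of the datum

Consider the datum $E(\Lambda\chi\omega,0)$. Glue $U^a$ to the solution whose smooth datum agrees with this one outside a small ball. Lemma 4.2 produces a solution $V^a$. We use symmetric data and radial cut-offs, so that $V^{-a}=SV^a$.

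We identify $e_1^\perp$ with $\mathbb R^2=\mathbb C$. The *stereographic coordinate* of $u$ is $2(u_2+iu_3)/(1+u_1)$. Let $G_t$ be the fundamental solution of $(1-i\lambda)\partial_t=\Delta$.

**Lemma 5.3.** *For $\Lambda$ close to $\Lambda_*$ and $|\lambda|$ small, the solutions $V^a$, $a\in I$, are global and uniformly tame, and Remark 4.3 applies to them. For large $t$ their stereographic coordinates satisfy*
$$\|\nabla^j(w(t)-\mu(a)G_t)\|\le c_jt^{-5/4-j/2}.\tag{5.2}$$
*The function $\mu:I\to\mathbb R^2$ is continuous and odd, $\mu(a_*)\ne0$, and $\mu(I)$ has zero area.*

*Proof.* For $(\Lambda,\lambda,a)=(\Lambda_*,0,0)$ the solution is $E(e^{t\Delta}(\Lambda_*\chi\omega),0)$. At a large time $T_0$, its rescaling satisfies the smallness condition of Lemma 9.2.

By Lemma 4.2, $V^a(T_0)$ exists for nearby parameters. In $H^5$ it is continuous in the parameters, and Hölder continuous in $a$ with any exponent less than one. Compare $V^a$ with the constant $e_1$ on large annuli, using Lemma 4.1 and Remark 4.3. This shows that $V^a(T_0)-e_1$ and its gradient decay faster than any power, uniformly.

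By interpolation, $V^a(T_0)$ is continuous in the parameters, and $\frac34$-Hölder in $a$, in the weighted norm of Lemma 9.2. That lemma gives global existence, the bounds for $t\ge T_0$, and (5.2). The curve $\mu$ is $\frac34$-Hölder, so its image has zero area.

Let $\lambda=0$ and $a=a_*$. The third component of a solution satisfies $\partial_tu_3=\Delta u_3+|\nabla u|^2u_3$. By Lemma 5.2(c) it is nonnegative for the approximations in Lemma 4.2(a), hence for $V^{a_*}$. Its integral is therefore positive and nondecreasing, and so $\mu(a_*)\ne0$. This persists for small $\lambda$. ∎

From now on $\Lambda$ is fixed, and $\gamma,\psi,\psi^*$ refer to it.

### 5.3. Amplification of the noise

Choose $\Lambda'$ such that
$$\gamma':=\gamma(\Lambda')>\max\{4,(k+1)/2\}$$
and $0$ is not an eigenvalue of $\mathcal L_{\Lambda'}$. The second condition excludes only countably many values. Let $\psi'$ and $\mathcal R'$ refer to $\Lambda'$.

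For small $\lambda$, the implicit function theorem gives a fixed point $\bar h$ of $\mathcal R'$ near $0$. The operator $A=D\mathcal R'(\bar h)$ has a simple, strictly dominant eigenvalue $\beta$ near $4^{\gamma'}$, with eigenvector $e$ near $(0,\psi')$. Thus $\beta^{-j}A^j\to e^*(\cdot)\,e$ for a functional $e^*$. We use an equivalent norm in which $\|A\|=\beta$. For small $\xi$ let
$$\mathcal P(\xi)=\lim_{j\to\infty}\mathcal R'^{\,j}(\bar h+\beta^{-j}\xi e).$$
Consecutive terms differ by $O(|\xi|^2|\beta|^{-j})$, also for small complex $\xi$ and $\lambda$. So $\mathcal P$ is analytic in $(\xi,\lambda)$, and $\mathcal R'\mathcal P(\xi/\beta)=\mathcal P(\xi)$.

Let $Y^\xi$ be the solution on $(0,1]$ whose state at time $4^{-j}$ is $\mathcal P(\beta^{-j}\xi)$. It is tame, and it takes the datum $\Omega_{\Lambda'}$ regularly away from the origin. For $\lambda=0$,
$$\partial_\xi Y^\xi|_{\xi=0}=t^{\gamma'}\psi'(x/\sqrt t)\,e_3.\tag{5.3}$$

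Let $g_*=\chi_{r_*}e_2$, with $r_*$ so small that $\cos\Theta_{\Lambda'}>0$ on $B_{2r_*}$. For $\delta>0$ and $\rho=2^{-J}$ put
$$g^\rho=\delta\beta^{-J}\rho^{-1}g_*(\cdot/\rho),\qquad\widetilde W_t=\rho^{-1}W_{\rho^2t},\qquad[\widetilde W]=\sup_{t\ge0}\frac{|\widetilde W_t|}{1+t}.$$
Since $\beta>2^{k+1}$, we have $\|g^\rho\|_{C^k}\to0$ as $\rho\to0$. Let $\widetilde Y^\rho$ solve (2.1) with coefficient $g^\rho$ and the smooth datum $Y^0(\rho^2)$.

**Lemma 5.4.** *There are $c_0>0$ and a linear functional $\Xi$, with $|\Xi(\widetilde W)|\le c[\widetilde W]$, such that the following hold uniformly in small $\rho$ and in paths with $\delta[\widetilde W]\le c_0$.*

*(a) $\widetilde Y^\rho$ exists on $[0,\frac12]$, satisfies (3.2) with $t_0=0$, and takes its datum regularly away from the origin.*

*(b) For each $t\in(0,\frac12]$, we have $\|\widetilde Y^\rho(t)-Y^{\delta\Xi(\widetilde W)}(t)\|_{H^5}\to0$ as $\rho\to0$.*

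*If $\widetilde W$ is a Wiener process, then $\Xi(\widetilde W)$ is a nondegenerate centred Gaussian variable.*

*Proof.* For $0\le j\le J$, let $\bar h+h_j$ be the state of $\widetilde Y^\rho(\cdot-\rho^2)$ at time $4^j\rho^2$. Then $h_0=0$. On the $j$-th step, rescaled to $[1,4]$, the product $Wg^\rho$ becomes
$$z_j(t,y)=\delta\beta^{-J}\widetilde W_{4^jt-1}\,g_*(2^jy),\qquad\|z_j\|_{C([1,4];H^6)}\le c\,c_0\beta^{-J}4^{4j}.$$
By Lemma 9.1 there is a bounded operator $A'$ such that
$$h_{j+1}=Ah_j+A'z_j+O(\|h_j\|^2+\|z_j\|^2).$$
As $\beta>4^4$, induction gives $\|h_j\|\le c\,c_0\beta^{j-J}$ when $c_0$ is small. This yields (3.2), the first condition in (4.1), and $\|\partial_t\widetilde Y^\rho\|\le ct^{-1/4}$. Hence (a) holds.

Define $\xi=\delta\Xi(\widetilde W)=\sum_{j\ge0}\beta^{J-j-1}e^*(A'z_j)$, which does not depend on $J$. Let
$$d_j=\|\bar h+h_j-\mathcal P(\beta^{j-J}\xi)\|.$$
For $j=\lfloor J/2\rfloor$, summing the recursion gives $\beta^{J-j}h_j-\xi e\to0$, and so $\beta^{J-j}d_j\to0$. For larger $j$,
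$$d_{j+1}\le\beta(1+c\beta^{j-J})d_j+c\|z_j\|.$$
Therefore $\max_{J/2\le j\le J}d_j\to0$, which gives (b).

It remains to find a Cameron–Martin path with $\Xi\ne0$. By continuity we may take $\lambda=0$. Let $\widetilde W$ be smooth and nondecreasing, with $\widetilde W_t=1$ for $t\ge1$. Linearise in the amplitude of the noise, in the variable $M=Zm$ and with $\rho=1$. The third component satisfies
$$\partial_t\varphi=\Delta\varphi+t^{-1}\mathcal V_{\Lambda'}(x/\sqrt t)\,\varphi+\widetilde W'_{t-1}\,\chi_{r_*}\cos\Theta_{\Lambda'}(x/\sqrt t),\qquad\varphi(1)=0.$$
The source is nonnegative and nonzero, so
$$\lim_{t\to\infty}t^{-\gamma'}\langle\varphi(t,\sqrt t\,\cdot),\varpi\psi'\rangle>0.$$
The linearisations of $M$ and $m$ differ by a bounded function with fixed compact support. So this limit equals $\Xi(\widetilde W)$. ∎

## 6. Stability of dissipative solutions

In this section we extend Lemma 5.2(a) from classical to dissipative solutions.

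A *configuration* is a pair $(u,g)$ with the following properties.

- The map $u:\mathbb R^3\to\mathbb S^2$ is smooth off the origin and constant outside a compact subset of $D$.
- We have $g\in C_c^\infty(D;\mathbb R^3)$ and $\|g\|_{C^2}\le1/2$.
- On some ball $B_{4r_0}\subset D$, we have $g=0$ and $u=R\Omega_\Lambda$ with $R\in SO(3)$.

Let $\bar u$ solve (2.1) with coefficient $g$ and a smooth datum equal to $u$ outside $B_{r_0/2}$. For paths with $|W|\le1$, it exists for a fixed short time and has uniform bounds.

Suppose that $U$ takes the datum $\Omega_\Lambda$ regularly near $\{r_0\le|x|\le2r_0\}$. Let $\mathcal JU$ be obtained by gluing $RU$ to $\bar u$ with $\chi_{r_0}$, and $\bar u$ to its constant datum near $\partial D$. Then $\mathcal JU$ has residual $O(t^\infty)$, and
$$\mathcal JU-\mathcal JU'=\chi_{r_0}R(U-U')+O(t^\infty).\tag{6.1}$$
For a dissipative solution $m$, and $K$ as in Lemma 5.2(a), put
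$$d_K(t)=\min_{a\in K}\mathcal N_t(m,\mathcal JU^a).$$

**Proposition 6.1.** *There are $L\in4^{\mathbb N}$ and $\epsilon_0\in(0,\frac12)$, independent of small $\lambda$, such that for every configuration and every $N$ there is $\tau>0$ with the following property. Let $m$ be a dissipative solution with any initial datum and with coefficient $\tilde g$. Let $t\in4^{\mathbb Z}$, $t\le\tau$, and suppose that $|W|\le1$ on $[0,Lt]$ and*
$$\max\{t^N,\|\tilde g-g\|_{C^2}\}\le\epsilon\le\epsilon_0.$$
*If $d_K(t)\le\epsilon$, then $d_K(Lt)\le\epsilon/2$.*

*Proof.* Fix $L=4^{i+1}$, with $i$ large. Suppose that no $\epsilon_0$ works. Then there are counterexamples with $\epsilon_j\to0$ and convergent values of $\lambda$. The time $t_j$ of each may be taken as small as we like in terms of its configuration.

Rotate and rescale so that $R$ is the identity and $t_j=1$. Let $v_j$ be the comparison map realising $d_K(1)$. Near the origin it equals $U^{a_j}$, and we may assume $a_j\to a$. Put $U=U^a$. By the choice of $t_j$ we may also assume the following on $[1,L]$.

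- The balls on which $v_j=U^{a_j}$ exhaust $\mathbb R^3$, and the coefficients of $\mathcal A$ tend to zero.
- The residual of $v_j$ and the error in (6.1) are $o(\epsilon_j)$. Indeed, after rescaling they are $O(t_j^\infty)+O(t_j^{1/4}\|\tilde g-g\|_{C^2})$.
- The functions $\alpha,\zeta,\nabla\zeta$ of Lemma 3.1 for $v_j$ converge uniformly to those for $U$. The latter vanish at infinity.

*Step 1: the linear limit.* Put $w_j=(m_j-v_j)/\epsilon_j$, and let $\mathfrak d_j$ be the defect (2.3) divided by $\epsilon_j^2$. The Gronwall argument of Lemma 3.2 bounds $w_j$ in $L^\infty H^1\cap H^1L^2$. Along a subsequence, $w_j$ converges to some $w$, weakly in these spaces and strongly in $C([1,L];L^2_{\rm loc})$.

Since $2w_j\cdot v_j=-\epsilon_j|w_j|^2$, we have $w\cdot U=0$. Equation (2.2) is quadratic in $m$, so $w$ satisfies its linearisation at $U$. The linearised equation gives $U\times\Delta w\in L^2L^2$, and $w\cdot U=0$ gives $U\cdot\Delta w\in L^2L^2$. Thus $w\in L^2H^2$ and
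$$P_U\big(\partial_tw-\lambda U\times\partial_tw-\Delta w-|\nabla U|^2w\big)=0.\tag{6.2}$$
Test (6.2) with $P_U\partial_tw=\partial_tw-w\times\zeta$. This shows that $w$ satisfies (3.1) with $\mathfrak d=0$, $\mathcal A=0$ and $f=0$.

*Step 2: the remainder is not amplified.* Apart from $-\|\partial_tw\|^2$, every term on the right of (3.1) contains either the factor $\mathcal Aw-f$, or an undifferentiated $w$ multiplied by $\alpha$, $\zeta$ or $\nabla\zeta$. The time integrals of these terms for $w_j$ therefore converge to those for $w$.

Subtract the two identities, and put $z_j=w_j-w$. Weak convergence gives
$$\|\nabla z_j(L)\|^2+2\mathfrak d_j(L)+2\int_1^L\|\partial_tz_j\|^2=\|\nabla z_j(1)\|^2+2\mathfrak d_j(1)+o(1)\le1+o(1).$$
Since $\mathfrak d_j\ge0$, it follows that $\|z_j(L)\|\le1+\sqrt{L/2}+o(1)$. Hence
$$\|z_j(L)\|_L^2+2L^{-1/2}\mathfrak d_j(L)\le5L^{-1/2}+o(1).\tag{6.3}$$

*Step 3: the linear part is absorbed.* Parabolic smoothing for (6.2) gives $\|w(4)\|_{H^5}\le c$, with $c$ independent of $L$. Let $\hat u_j$ be the classical solution whose value at time $4$ is the normalisation of $U^{a_j}(4)+\epsilon_jw(4)$. By Lemma 9.1,
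$$\hat u_j(L)=U^{a_j}(L)+\epsilon_jw(L)+o(\epsilon_j).$$
By Lemma 5.2(a) there is $a_j'\in K$ with
$$\|\hat u_j(L)-U^{a_j'}(L)\|_L\le c\kappa^i\epsilon_j.$$
Together with (6.1) and (6.3), this gives
$$\limsup_j\,d_K(L)/\epsilon_j\le\sqrt5\,L^{-1/4}+c\kappa^i.$$
For large $i$ the right side is less than $1/2$, a contradiction. ∎

## 7. The gate

We now connect a small copy of $\Omega_\Lambda$ to a large one. There is no noise in this section.

Let $\theta_0^\circ=\Lambda(1-\chi_4)\omega$, and let $u^\circ$ be the solution with datum $E(\theta_0^\circ,0)$. For $\lambda=0$ it is given by the heat equation, and its state tends to $0$. Fix $T_1\in L^{\mathbb N}$ such that, for small $\lambda$, the state at time $T_1$ lies in the domain of $\sigma$ and
$$\|u^\circ(T_1)-U^0(T_1)\|_{T_1}\le\epsilon_0/4.\tag{7.1}$$

Let $x_\pm=(\pm1,0,0)$, and let $f_*=\chi_{1/4}(\cdot-(0,3,0))$. For small $\ell$ put
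$$\theta_0=\theta_0^\circ+\Lambda'\sum_\pm(\chi_\ell\,\omega)(\cdot-x_\pm).$$
This function is odd in $x_1$. Given a rotation $Q$ about $e_1$, a number $|b|\le1$ and a small $r\in2^{\mathbb Z}$, define
$$\Gamma=QE(\Lambda\chi_r\omega,0)\ \text{ in }B_{1/2},\qquad\Gamma=E(\theta_0,r^3bf_*)\ \text{ elsewhere}.$$
Thus $\Gamma=Q\Omega_\Lambda$ near $0$ and $\Gamma=\Omega_\Lambda$ outside $B_8$. Moreover,
$$\|\Gamma-u^\circ(0)\|_{H^1}\le c(\ell^{1/2}+r^{1/2}).\tag{7.2}$$

The *background solution* has the smooth datum $E(\tilde\theta_0,r^3bf_*)$, where $\tilde\theta_0$ is odd in $x_1$ and equals $\theta_0$ outside the balls $B_{\ell/16}(x_\pm)$. We glue three pieces to it:

- $QV^a_r$ near $0$, with the cut-off $\chi_{1/8}$;
- $Y^\xi(t,\cdot-x_+)$ near $x_+$, with the cut-off $\chi_{\ell/8}(\cdot-x_+)$;
- the image of the second piece under $S$, near $x_-$.

Lemma 4.2 turns the glued map into a solution $u^{a,\xi}$ with datum $\Gamma$. Its bounds are uniform in $r,Q,b,a,\xi$.

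**Lemma 7.1.** *For every sufficiently small $\ell$ there are $\lambda_0,\xi_0>0$ such that the following holds for $|\lambda|\le\lambda_0$. There are $C^1$ functions $p:[-\xi_0,\xi_0]\to\mathbb R^2$ and $q:[-\xi_0,\xi_0]\to(0,\infty)$, with $\det(p,p')\ne0$. For small $r$ the solution $u^{a,\xi}$ exists up to time $T_1$, and its state $h^{a,\xi}$ at that time satisfies*
$$\sigma(h^{a,\xi})=r^3\big(\Phi(a,\xi)+o(1)\big),\qquad\Phi(a,\xi)=Q\mu(a)\cdot p(\xi)+b\,q(\xi),\tag{7.3}$$
*uniformly as $r\to0$.*

*Proof.* *Step 1: the expansion.* For $\mu\in\mathbb R^2$ and $b\in\mathbb R$, let $v(\xi,\mu,b)$ be the glued map above with two changes. We replace $r^3b$ by $b$, and we replace $QV_r^a$ by the map with stereographic coordinate $\mu G_t$. By (9.1), the residual of $v(\xi,\mu,b)$ is $O(t^\infty)+O(|\mu|^3t^{-c})$.

The map $v(\xi,0,0)$ is tame. For $\xi=\lambda=0$, the solution it produces is $E(e^{t\Delta}\theta_0,0)$. For small $\ell$, the state of this solution at time $T_1$ lies in the domain of $\sigma$. By Lemma 4.2 the same holds for small $\xi$ and $\lambda$.

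For small $s\in4^{\mathbb Z}$, start the equation at time $s$ from $v(\xi,\mu,b)(s)$. Let $\Sigma_s(\xi,\mu,b)$ be the value of $\sigma$ at time $T_1$. By Lemma 4.2(b), $\Sigma_s$ is defined for $|\mu|+|b|\le s^c$, and its derivatives in $(\xi,\mu,b,\lambda)$ up to order three are $O(s^{-c})$. Since $v(\xi,0,0)$ is invariant under $S$,
$$\Sigma_s(\xi,0,0)=0.$$

Let $(p_s,q_s)=\nabla_{\mu,b}\Sigma_s(\xi,0,0)$. The bound on the residual gives
$$\Sigma_s-\Sigma_{s/4}=O(s^\infty)+O(|\mu|^3s^{-c}).$$
Take $|\mu|+|b|=s^N$ with $N$ arbitrary, and use Taylor's formula. We obtain
$$(p_s,q_s)-(p_{s/4},q_{s/4})=O(s^\infty).$$
These differences are $O(s^{-c})$ in $C^2$ as functions of $(\xi,\lambda)$. By interpolation, $(p_s,q_s)$ converges in $C^1$ to a limit $(p,q)$, with error $O(s^\infty)$.

By (5.2) and Lemma 4.2(a), for $s\ge r$,
$$u^{a,\xi}(s)=v(\xi,r^3Q\mu(a),r^3b)(s)+O(r^4s^{-c})+O(s^\infty).$$
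Taking $s$ comparable to a small power of $r$ proves existence up to $T_1$ and (7.3).

*Step 2: a formula for the coefficients.* Write $p=(p^{(2)},p^{(3)})$ for the components along $e_2$ and $e_3$. By continuity it suffices to show that, at $\lambda=\xi=0$,
$$p^{(2)}=0,\qquad p^{(3)}>0,\qquad q>0,\qquad\partial_\xi p^{(2)}\ne0.\tag{7.4}$$
Let $\theta=e^{t\Delta}\theta_0$. Errors $O(s^\infty)$ at time $s$ do not affect the limits, so we may linearise about $E(\theta,0)$. By (5.1), the second component solves
$$\partial_t\varphi=\Delta\varphi+|\nabla\theta|^2\varphi.\tag{7.5}$$

We shall use the following form of the comparison principle. If two potentials differ by at most $C$ in $L^1(dt;L^\infty)$, then the solutions with the same nonnegative datum differ by a factor of at most $e^C$. With constants independent of $\ell$, we have
$$\big\||\nabla\theta|^2-t^{-1}\mathcal V_\Lambda(\cdot/\sqrt t)\big\|_\infty\le ct^{-5/2}\ \ (t\ge1),\qquad\int_{\ell^2}^1\|\nabla\theta\|_\infty^2\,dt\le c,\qquad|\nabla\theta|^2\le\frac ct .$$
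Consequently, for solutions of (7.5) the limit
$$\mathcal T(\varphi)=\lim_{t\to\infty}t^{-\gamma}\langle\varphi(t,\sqrt t\,\cdot),\psi^*\rangle$$
exists. It equals $\langle\varphi(t),\Psi(t)\rangle$ for every $t$, where $\Psi>0$ solves the adjoint equation and is even in $x_1$. For $t\ge1$, $\Psi$ is comparable to $t^{-\gamma-3/2}\psi^*(x/\sqrt t)$. For $t\le1$ we have $\Psi\le ct^{-c}$.

The state of $E(\theta,0)$ at time $T_1$ lies on the stable manifold. The kernel of $d\sigma$ there consists of vectors with decaying linear orbits, and $\mathcal T$ vanishes on these. Both functionals are positive on $(0,\psi)$. Hence $d\sigma=c_1\mathcal T$ with $c_1>0$. Since the potential in (7.5) is nonnegative,
$$p^{(3)}\ge c_1\langle G_1,\Psi(1)\rangle>0,\qquad q\ge c_1\langle e^\Delta f_*,\Psi(1)\rangle>0.$$

A mass $\mu_2e_2$ replaces $\theta$ by $\theta+\mu_2G$. This keeps the state on the stable manifold, so $p^{(2)}=0$.

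Let $\varphi$ now be the solution of (7.5) generated by $\partial_\xi v(s)$. By (5.3) it is odd in $x_1$ and nonnegative for $x_1>0$. In particular $\mathcal T(\varphi)=0$. The relation $d\sigma=c_1\mathcal T$ also holds along $\theta+\mu_2G$, with $c_1$ continuous in $\mu_2$. Duhamel's formula for the perturbed potential therefore gives
$$\partial_\xi p_s^{(2)}=2c_1\int_s^\infty\!\!\int(\nabla\theta\cdot\nabla G)\,\varphi\,\Psi\,dx\,dt+O(s^\infty).\tag{7.6}$$

*Step 3: bounds for $\varphi$.* Put $\phi=t^{\gamma'}\psi'((x-x_+)/\sqrt t)$. It solves (7.5) with the potential replaced by $t^{-1}\mathcal V_{\Lambda'}((x-x_+)/\sqrt t)$. For $x_1>0$ and $t\le\ell^2$, the two potentials differ by at most $c/(\ell\sqrt t)$, whose time integral is bounded.

Take $N\ge\sup\mathcal V_{\Lambda'}$. Then $\phi-C\ell^{2\gamma'}(t/\ell^2)^N$ is a subsolution for the self-similar potential. By Lemma 5.1, $\psi'\le ce^{-|y|^2/4}$. So for large $C$ this subsolution is negative when $|x-x_+|\ge\ell/8$ and $t\le\ell^2$. Comparison in the half-space gives
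$$c^{-1}\big(\phi-C\ell^{2\gamma'}(t/\ell^2)^N\big)\le\varphi\le c\,\phi\qquad(x_1>0,\ s\le t\le\ell^2).$$

Let $A_\ell=\ell^{2\gamma'+3}$. The upper bound gives $\|\varphi(t)\|_{L^1}\le cA_\ell$ for $t\le1$. Since $\langle|\varphi|,\Psi\rangle$ is nonincreasing in time,
$$\langle|\varphi(t)|,\Psi(t)\rangle\le cA_\ell\max\{1,t^{-c}\}.\tag{7.7}$$
The lower bound, at a time equal to a small multiple of $\ell^2$, gives mass at least $A_\ell/c$ near $x_+$. Comparison with the Dirichlet heat flow in the half-space then yields, for small $s$,
$$\varphi\ge A_\ell/c\qquad\text{on }[1,2]\times B_{1/2}(x_+).\tag{7.8}$$

*Step 4: the sign of the integral.* Write $\theta^\circ=e^{t\Delta}\theta_0^\circ=f(t,\varrho)\,\omega$, where $\varrho=|x|$ and $f\ge0$. The radial derivative $f'$ satisfies
$$\partial_tf'=f'''+\frac2\varrho f''-\frac4{\varrho^2}f'+\frac4{\varrho^3}f .$$
It is nonnegative at $t=0$ and at $\varrho=0$, so it is positive for $t,\varrho>0$. Thus $\nabla\theta^\circ\cdot\nabla G$ has the sign of $-x_1$. By (7.8), the contribution of $\theta^\circ$ to the integral in (7.6) is at most $-A_\ell/c$.

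The function $\theta_0-\theta_0^\circ$ has $L^1$ norm $O(\ell^3)$ and is supported at distance at least $1/2$ from the origin. Hence
$$|\nabla(\theta-\theta^\circ)\cdot\nabla G|\le c\ell^3t^{-4}e^{-1/(ct)}.$$
By (7.7), its contribution is $O(\ell^3A_\ell)$. For small $\ell$ the integral is therefore negative and bounded away from zero as $s\to0$. This proves (7.4). ∎

The term $bq$ in (7.3) breaks the symmetry. Without it, the symmetric solution $a=0$ would pass through the gate without acquiring a sign.

**Proposition 7.2.** *Let $\nu$ be a nondegenerate centred Gaussian measure on $\mathbb R$, and let $\epsilon>0$. There are $Q$, $b$, an arbitrarily small $r$, a time $T_2\ge T_1$ in $L^{\mathbb N}$, a number $\xi_*$ and a compact set $\mathcal G\subset I\times[-\xi_0,\xi_0]$ with the following properties.*

*(a) $\big|\int\mathrm{sign}(\xi-\xi_*)\,d\nu\big|\le1/2$.*

*(b) For every $a\in I$, we have $\nu\{\xi:|\xi|\le\xi_0,\ (a,\xi)\notin\mathcal G\}\le\epsilon$.*

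*(c) For $(a,\xi)\in\mathcal G$, the solutions $u^{a,\xi}$ are uniformly tame on $(0,T_2]$. For some sign $s$,*
$$\|u^{a,\xi}(T_2)-U^{sa_*}(T_2)\|_{T_2}\le\epsilon_0/4.$$
*If $a=\pm a_*$, then $s=\pm\,\mathrm{sign}(\xi-\xi_*)$.*

*Proof.* The argument of $p$ is strictly monotone, and we may assume that $\xi_0$ was chosen so that it varies by less than $\pi$. For each $\xi_*$ near $0$, (a) holds, and there is a rotation $Q$ with
$$\mathrm{sign}\big(Q\mu(a_*)\cdot p(\xi)\big)=\mathrm{sign}(\xi-\xi_*).$$
These rotations fill an arc. Choose $\kappa_1$ so that intervals of length $2\kappa_1$ have measure at most $\epsilon/2$. For small $|b|$, uniformly on a closed subarc, $\Phi(\pm a_*,\xi)$ has the sign $\pm\,\mathrm{sign}(\xi-\xi_*)$ whenever $|\xi-\xi_*|\ge\kappa_1$.

The curve $p/q$ is injective. So at most countably many lines have positive measure for the image of $\nu|_{[-\xi_0,\xi_0]}$ under $p/q$. Write those that miss the origin as $\{z:n_i\cdot z=1\}$. For $b\ne0$, the zero set of $\Phi(a,\cdot)$ can have positive measure only if
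$$\mu(a)=-bQ^{-1}n_i\quad\text{for some }i.$$
Since $\mu(I)$ has zero area, almost every pair $(b,Q)$ avoids this for all $a$ and $i$. Fix such a pair in the range above. By compactness of $I$ there is $\kappa_2>0$ with $\nu\{|\Phi(a,\cdot)|\le\kappa_2\}\le\epsilon/2$ for all $a$. Then (b) holds for
$$\mathcal G=\{(a,\xi):|\Phi(a,\xi)|\ge\kappa_2,\ |\xi-\xi_*|\ge\kappa_1\}.$$

For small $r$, (7.3) shows that $\sigma(h^{a,\xi})$ has the sign of $\Phi(a,\xi)$ on $\mathcal G$. By Lemma 5.2(b), these states form compact subsets of the basins of $\mathsf h(\pm a_*)$. This gives $T_2$ and (c). ∎

## 8. The main result

The constants are fixed in the order $\Lambda$, $(L,\epsilon_0)$, $T_1$, $\Lambda'$, $\ell$, $\lambda_0$. We decrease $c_0$ so that $\delta[\widetilde W]\le c_0$ implies $\delta|\Xi(\widetilde W)|\le\xi_0/2$.

### 8.1. Proof of Theorem 2.3

We construct configurations $(u_n,g_n)$, with associated $R_n$, $\mathcal J_n$ and $d^n_K$. We also choose integers $N_n$ and times $t_n\in L^{\mathbb Z}$. We require that $t_n\le4^{-n}$, that $\epsilon_n:=t_n^{N_n}\le\epsilon_0$, and that Proposition 6.1 applies with $N=N_n$ up to time $t_n$.

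Each modification will be as small as we please. We can therefore arrange that $(u_n,g_n)$ converges to a pair $(M_0,g)$ with
$$\|M_0-u_n\|_{H^1}+\|g-g_n\|_{C^k}\le\epsilon_n.\tag{8.1}$$
To start, let $g_1=0$. Obtain $u_1$ by making $M_*$ constant near $0$ and inserting a small rotated copy of $E(\Lambda\chi\omega,0)$.

*Step 1: the next configuration.* Choose $\delta$ so that $\mathbb P(\delta[\widetilde W]>c_0)\le2^{-n}$ for a Wiener process $\widetilde W$. Apply Proposition 7.2 to the law $\nu$ of $\delta\Xi(\widetilde W)$, with tolerance $2^{-n}$.

Let $\Gamma^\rho$ be obtained from $\Gamma$ by inserting $Y^0(\rho^2,\cdot-x_+)$ with the cut-off $\chi_{\ell/2}(\cdot-x_+)$, normalising, and doing the same symmetrically at $x_-$. Then $\Gamma^\rho$ is smooth off the origin. As $\rho\to0$, $\Gamma^\rho-\Gamma$ tends to zero in $H^1$ and, by Lemma 4.1, smoothly away from $x_\pm$.

For small $r_n$ with $r_n^2\in L^{\mathbb Z}$, and with $\hat g=g^\rho(\cdot-x_+)$, define
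$$u_{n+1}=\begin{cases}R_n\Gamma^\rho(\cdot/r_n)&\text{in }B_{8r_n},\\u_n&\text{elsewhere},\end{cases}\qquad g_{n+1}=g_n+r_n^{-1}R_n(\hat g+S\hat g)(\cdot/r_n).$$
This is a configuration. It is arbitrarily close to $(u_n,g_n)$ if first $r_n$ and then $\rho$ is small.

Put $\widetilde W_t=(\rho r_n)^{-1}W_{(\rho r_n)^2t}$. The variable $\delta\Xi(\widetilde W)$ is a Wiener integral. Restrict this integral to the increments of $W$ on $[t_{n+1},t_n]$, and normalise it to have law $\nu$. Call the result $\xi_n$, and put
$$\eta_n=\mathrm{sign}(\xi_n-\xi_*).$$
Then $|\mathbb E\eta_n|\le1/2$. For any $\kappa_3\in(0,\xi_0/2)$, the event
$$\mathcal E_n=\Big\{\sup_{[0,t_n]}|W|\le1,\quad\delta[\widetilde W]\le c_0,\quad|\delta\Xi(\widetilde W)-\xi_n|\le\kappa_3\Big\}$$
has probability at least $1-c2^{-n}$, provided that first $\rho$ and then $t_{n+1}$ is small.

The parameters will be chosen in the order $r_n,\ \tau,\ \kappa_3,\ \rho,\ N_{n+1},\ t_{n+1}$, where $\tau$ is an auxiliary time. In Steps 2 and 3, $m$ is any dissipative solution for a pair $(M_0,g)$ satisfying (8.1) at stages $n$ and $n+1$.

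We take $r_n$ so small that $t_n=L^jT_2r_n^2$ with $2^{-j}\epsilon_0\le\epsilon_n$. If $|W|\le1$ on $[0,t_n]$, iteration of Proposition 6.1 gives, for $i=1,2$,
$$d^n_K(T_ir_n^2)\le\epsilon_0\quad\Longrightarrow\quad d^n_K(t_n)\le\epsilon_n.\tag{8.2}$$

*Step 2: every solution is captured.* We claim that
$$\sup_{[0,t_n]}|W|\le1\quad\Longrightarrow\quad d^n_I(t_n)\le\epsilon_n.\tag{8.3}$$
Apply Lemma 3.2 on $[0,T_1r_n^2]$, with $v=\mathcal J_nu^\circ_{r_n}$ and $t_0=r_n^2$. For small $r_n$, the constant in (3.2) depends only on $u^\circ$ and $T_1$. By Remark 4.3, (7.2) and (8.1),
$$\mathcal N_{T_1r_n^2}(m,v)\le c(\ell^{1/2}+r^{1/2})+o(1).$$
Here $o(1)$ is small when $r_n$, $\rho$ and $\epsilon_{n+1}$ are successively small. The constant $c$ does not depend on $\ell$ or $n$. So $\ell$ can be fixed in advance, and $r$ chosen, so that the right side is at most $\epsilon_0/2$. Now (7.1), (6.1) and (8.2) give (8.3). This argument uses no information about $m$ at smaller scales.

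*Step 3: every solution passes through the gate.* For $a\in I$, define $\hat a\in I$ by $U^{\hat a}_{rr_n}=U^a$. The map $a\mapsto\hat a$ is an iterate of $F^{-1}$, so it fixes $\pm a_*$. We claim that, on $\mathcal E_n$, if
$$\mathcal N_{t_{n+1}}(m,\mathcal J_{n+1}U^a)\le\epsilon_{n+1}\quad\text{and}\quad(\hat a,\xi_n)\in\mathcal G,\tag{8.4}$$
then
$$d^n_{\{sa_*\}}(t_n)\le\epsilon_n,\tag{8.5}$$
where $s$ is the sign assigned to $(\hat a,\xi_n)$ by Proposition 7.2(c).

Repeat the gluing of Section 7 for the datum $\Gamma^\rho$, with central piece $QV_r^{\hat a}$ and with $\widetilde Y^\rho$ in place of $Y^\xi$. Rescale by $r_n$, apply $\mathcal J_n$, and call the result $v^\rho$. By Lemmas 4.1 and 5.4(a), it is defined on a time interval independent of $\rho$. It satisfies (3.2) with $t_0=0$, and its residual for $g_{n+1}$ is $O(t^\infty)$. These bounds are uniform in $\rho$, $a$ and the path.

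For fixed $\rho$ we have $v^\rho-\mathcal J_{n+1}U^a=O(t^\infty)$. Near the origin this is Lemma 4.2(a) for $V^{\hat a}$, and elsewhere it is Lemma 4.1. For small $t_{n+1}$, Lemma 3.2 together with (8.1) and (8.4) therefore gives
$$\mathcal N_\tau(m,v^\rho)\le c\,t_{n+1}^{-c}\,\epsilon_{n+1}+O(\tau^\infty).$$

Let $\hat v=\mathcal J_nu^{\hat a,\xi_n}_{r_n}$. By Lemmas 5.4(b) and 4.2(a),
$$\|v^\rho(\tau)-\hat v(\tau)\|_\tau\le O(\tau^\infty)+o(1),$$
where $o(1)$ refers to $\rho,\kappa_3\to0$ with $\tau$ and $r_n$ fixed.

The residual of $\hat v$ for $g$ is $O(t^\infty)+O(\|g-g_n\|_{C^2})$ in $L^2$. By Remark 4.3 this is uniform in $r_n$. A second application of Lemma 3.2, on $[\tau,T_2r_n^2]$, yields
$$\mathcal N_{T_2r_n^2}(m,\hat v)\le O(r_n^\infty)+\tau^{-c}\Big(O(\tau^\infty)+o(1)+c\,t_{n+1}^{N_{n+1}-c}\Big).$$
Choosing the parameters in the stated order makes this at most $\epsilon_0/2$. Proposition 7.2(c), (6.1) and (8.2) now give (8.5).

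This completes the construction. The modifications are supported in shrinking balls, so $M_0$ and $g$ are smooth off the origin.

*Step 4: the recursion.* Consider any dissipative martingale solution, and let $t_n\le T$. Put
$$\phi_n=t_n^{-3/2}\chi(\cdot/\sqrt{t_n})\,R_ne_3.$$
Let $s_n=1$ if $\langle M(t_n),\phi_n\rangle>0$, and $s_n=-1$ otherwise. By Lemma 5.2(c), symmetry and continuity in $\lambda$,
$$\langle R_nU^{\pm a_*}(t_n),\phi_n\rangle=\pm c_*,\qquad c_*>0 .$$
On the support of $\phi_n$ we have $|M-m|\le\epsilon_n|W|$. Taking $t_n$ small, we conclude that on $\mathcal E_n$ the bound (8.5) implies $s_n=s$.

Suppose that $|W|\le1$ on $[0,t_{n+1}]$. By (8.3) at stage $n+1$, the least minimiser $a$ in the definition of $d_I^{n+1}(t_{n+1})$ satisfies the first condition in (8.4). It is $\mathcal F_{t_{n+1}}$-measurable, and hence independent of $\xi_n$. By Proposition 7.2(b) and Step 3,
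$$d^n_{\{s_na_*\}}(t_n)\le\epsilon_n$$
outside an event of probability $c2^{-n}$.

Use this conclusion at stage $n+1$, and apply Step 3 with $a=s_{n+1}a_*$. Proposition 7.2(c) gives
$$\mathbb P(s_n\ne\eta_ns_{n+1})\le c2^{-n}.\tag{8.6}$$

*Step 5: Tsirelson's argument.* Let $n<i<j$. Let $H$ be a function of the increments of $W$ after time $t_i$, with $|H|\le1$. By (8.6),
$$\big|\mathbb E[s_nH]-\mathbb E[s_j\eta_{j-1}\cdots\eta_nH]\big|\le c2^{-n}.$$
The variables $s_j,\ \eta_{j-1},\dots,\eta_i$ and $\eta_{i-1}\cdots\eta_nH$ are independent. So the second expectation is at most $2^{i-j}$ in absolute value. Letting $j\to\infty$ gives $|\mathbb E[s_nH]|\le c2^{-n}$.

As $i\to\infty$, the increments after $t_i$ generate $\sigma(W)$. Hence
$$\mathbb E\big|\mathbb E[s_n\mid W]\big|\le c2^{-n},$$
which proves (2.4).

If $\lambda=0$, no smallness of $\lambda$ is needed. At stage $n$ we may then choose $\Lambda'$ and $\ell$ for the exponent $k+n$, leaving $\Lambda,L,\epsilon_0,T_1$ unchanged. This gives $g\in C_c^\infty$. ∎

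### 8.2. Proof of Corollary 2.4

Here $k$ denotes the time step and $\theta$ the parameter of the scheme, as in [17]. The scheme finds $v^j$, tangent to $m^j$ at the nodes, such that
$$\langle v^j-\lambda m^j\times v^j,w\rangle+\langle\nabla(m^j+\theta kv^j),\nabla w\rangle=\langle\mathcal A_{jk}m^j,w\rangle$$
for all finite element fields $w$ tangent to $m^j$ at the nodes. Then $m^{j+1}$ is the nodal normalisation of $m^j+kv^j$. As in the proof of [17, Lemma 5.3],
$$\tfrac12\|\nabla m^{j+1}\|^2+k\|v^j\|^2+(\theta-\tfrac12)k^2\|\nabla v^j\|^2\le\tfrac12\|\nabla m^j\|^2+k\langle\mathcal A_{jk}m^j,v^j\rangle.\tag{8.7}$$
For each path, Gronwall's lemma bounds $\max_j\|\nabla m^j\|$, $\sum_jk\|v^j\|^2$ and $\sum_j\|k\nabla v^j\|^2$.

Suppose that a sequence of interpolants $m_{h,k}$ converges in probability. A subsequence converges almost surely, and by these bounds it does so in $C([0,T];L^2)$. The limit $m$ is adapted to the completed filtration of $W$. It satisfies $|m|=1$ and (2.2), by the consistency estimates of [2] and [17, Section 6] applied path by path. It remains to verify (2.3).

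Put $\delta^j=m^{j+1}-m^j$ and $e^j=\delta^j-kv^j$. At the nodes, $|\delta^j|\le k|v^j|$ and $|e^j|\le k^2|v^j|^2/2$. Hence
$$\sum_j\|e^j\|\le c\sum_j\|kv^j\|_{L^4}^2\le c\sum_j\|kv^j\|^{1/2}\|kv^j\|_{H^1}^{3/2}\le ck^{1/4}.$$
By the symmetry of $\mathcal A$,
$$\sum_j|\langle\mathcal A_{jk}\delta^j,\delta^j\rangle|\le c\sum_j\big(\|kv^j\|_{H^1}\|\delta^j\|+\|e^j\|\big)\le ck^{1/4}.$$
So the sum of the last terms in (8.7) differs by $o(1)$ from $\int_0^t\langle\mathcal Am_{h,k},\partial_tm_{h,k}\rangle$, with $W$ frozen on each time step. Lemma 9.3 and lower semicontinuity give (2.3). Thus $Zm$ is a strong dissipative solution, which contradicts Theorem 2.3. ∎

## 9. Appendix

The first two lemmas are standard. We state them in the form used above.

**Lemma 9.1.** *Let $v:[1,4]\times\mathbb R^3\to\mathbb S^2$. Suppose that all space derivatives of $v$ and $\partial_tv$ are bounded, and that $\partial_tv\in L^2H^4$. Let $f$ be the residual of $v$ for $g=0$. If*
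$$\|u_1-v(1)\|_{H^5}+\|f\|_{L^2H^4}+\|Wg\|_{C([1,4];H^6)}$$
*is small, then (2.1) has a unique solution with $u(1)=u_1$ and $u-v\in L^2H^6\cap H^1H^4$. The norm of $u-v$ is at most a constant times this quantity. The solution is analytic in $(u_1,\lambda,Wg)$, and in any parameter on which $v$ depends analytically. The constants depend only on the bounds for $v$.*

*For smooth, compactly supported $g$, a smooth datum that is constant or equal to $\Omega_\Lambda$ outside a ball has a classical solution for a short time. A classical solution with bounded gradient satisfies interior bounds for all space derivatives of $u$ and $\partial_tu$.*

Indeed, (4.2) is strongly parabolic, since its principal matrix is a positive multiple of the identity plus a skew matrix. By energy estimates, its linearisation at $v$ is an isomorphism from $L^2H^6\cap H^1H^4$ onto $L^2H^4\times H^5$. The analytic implicit function theorem then applies. The constraint is preserved because $|u|^2-1$ solves a linear homogeneous equation. The last assertions are the usual local theory and interior regularity for strongly parabolic systems.

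In the stereographic coordinate, (2.1) with $g=0$ reads
$$(1-i\lambda)\partial_tw=\Delta w-\frac{2\bar w}{4+|w|^2}\,\nabla w\cdot\nabla w.\tag{9.1}$$

**Lemma 9.2.** *Suppose that $\epsilon=\sup(1+|x|)^5(|w_0|+|\nabla w_0|)$ is small. Then (9.1) has a global solution with*
$$|w|+\sqrt{1+t}\,|\nabla w|\le c\epsilon(1+t)^{-3/2}\big(1+|x|/\sqrt{1+t}\big)^{-5}.$$
*There is $\mu\in\mathbb C$, Lipschitz in $w_0$ and continuous in $\lambda$, such that*
$$\|\nabla^j(w(t)-\mu G_t)\|\le c_jt^{-5/4-j/2}\qquad(t\ge1).$$

*Proof.* This is the classical argument for irrelevant nonlinearities; compare [6]. Under the stated bound, the nonlinear term $\mathsf n$ is at most
$$c\epsilon^3(1+t)^{-11/2}\big(1+|x|/\sqrt{1+t}\big)^{-15}.$$
So Duhamel's map is a contraction in the corresponding norm. Put $\mu=\int w_0+(1-i\lambda)^{-1}\int_0^\infty\!\int\mathsf n$. For $s\le t/2$,
$$\|G_{t-s}(\cdot-y)-G_t\|\le c(|y|+\sqrt s)\,t^{-5/4}.$$
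This gives the estimate for $j=0$, since the times $s>t/2$ contribute less. Parabolic smoothing on $[t/2,t]$ gives it for all $j$. ∎

**Lemma 9.3.** *Let $m_j$ be bounded in $L^\infty H^1\cap H^1L^2$ and converge to $m$ in $C([0,T];L^2)$. Let $W_j$ converge uniformly to a continuous path $W$. Then*
$$\int_0^t\langle\mathcal A^{W_j}m_j,\partial_tm_j\rangle\to\int_0^t\langle\mathcal A^Wm,\partial_tm\rangle .$$

*Proof.* The integrals are Lipschitz in the path for the uniform norm, uniformly in $j$. We may therefore assume that $W_j=W$ is $C^1$. Then the integral equals
$$\tfrac12\langle\mathcal Am_j,m_j\rangle\big|_0^t-\tfrac12\int_0^t\langle(\partial_t\mathcal A)m_j,m_j\rangle,$$
which converges because $\mathcal A$ has order one. ∎

**Lemma 9.4.** *For every $M_0\in H^1(D;\mathbb S^2)$, every $g\in C_c^2(D;\mathbb R^3)$ and every $T$, there is a dissipative martingale solution.*

*Proof.* We follow the penalisation method of [4]. In the span of the first $N$ Neumann eigenfunctions, solve
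$$\langle\partial_tm-\lambda m\times\partial_tm-\mathcal Am+j(|m|^2-1)m,\phi\rangle+\langle\nabla m,\nabla\phi\rangle=0.$$
This is an ordinary differential equation, so its solution is adapted. Testing with $\partial_tm$ gives equality in (2.3), with $\frac j4\||m|^2-1\|^2$ added to the energy. Gronwall's lemma gives bounds in $L^\infty H^1\cap H^1L^2$ that depend on the path only through $\sup_{[0,T]}|W|$. So the laws of $(m,W)$ are tight in $C([0,T];L^2)\times C([0,\infty))$.

Apply Skorokhod's theorem as $N\to\infty$, test the limit equation with $m\times\phi$, and apply the theorem again as $j\to\infty$. The limit satisfies $|m|=1$ and (2.2). Lemma 9.3 and lower semicontinuity give (2.3). Independence of the future increments of $W$ from the past of $(m,W)$ is preserved under convergence in law. Hence $W$ is a Wiener process for the joint filtration. ∎
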